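\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\densset}{\mathscr{I}}
\newcommand{\vrepset}{\mathscr{X}_{>0}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\mainbox}[1]{\par\medskip\noindent\fbox{\parbox{0.98\textwidth}{#1}}\par\medskip}

\title{Solution of the ensemble $v$-representability problem\\ in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

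\begin{document}
\maketitle

\begin{abstract}
We show that every one-particle density of finite kinetic energy on $\T^d$ or $\R^d$ is the density of an ensemble ground state of $N$ fermions, with or without a repulsive interaction such as the Coulomb force. The potential has the form $\Delta\sqrt\rho/\sqrt\rho-u$ with a function $u\geq0$, and it defines a self-adjoint Hamiltonian in the sense of quadratic forms. In up to three dimensions, $u$ is locally bounded wherever the density is positive and mildly regular. As a consequence, a strictly positive density on the three-dimensional torus comes from a potential in $L^p$, $3/2<p<\infty$, if and only if it lies in $W^{2,p}$, and from a smooth potential if and only if it is smooth. The potential is unique up to a constant, and the universal functional is continuously differentiable at such densities.
\end{abstract}

\tableofcontents

\section{Introduction}

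Hohenberg and Kohn \cite{HK} defined the universal functional of density-functional theory on ground-state densities only. The scheme of Kohn and Sham \cite{KS} further presupposes that the density of an interacting system also belongs to a non-interacting one. Deciding which densities belong to a ground state of some external potential is the $v$-representability problem. The constrained search \cite{Levy79,Lieb} extends the functional to all densities of finite kinetic energy, but it does not produce potentials. Pure states are not enough in general \cite{Levy82,Lieb}, so we allow ensembles throughout. Even then, a rough density may call for a distributional potential \cite{EE,CCR}.

On lattices the problem was solved by Chayes, Chayes and Ruskai \cite{CCR}. Our starting point is the theorem of Sutter, Penz, Ruggenthaler, van Leeuwen and Giesbertz \cite{SPR}: every strictly positive density in $H^1(\T)$ is represented by a potential in $H^{-1}(\T)$. Corso added necessary conditions and uniqueness for non-interacting particles \cite{Corso1} and for interacting spinless fermions \cite{Corso2}, and the case of positive temperature is treated in \cite{SPR2}. All these continuum results are one-dimensional. They use the embedding $H^1\hookrightarrow L^\infty$, and \cite{SPR} asks for a different approach in $d\geq2$.

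In higher dimensions it is known that representable densities are dense \cite{Lieb,Garrigue22}. For non-interacting particles on closed manifolds, Su and Liu \cite{SuLiu} recently showed that the map from $L^p$ potentials to $W^{2,p}$ densities is locally invertible near a potential with a Fermi gap. They list the description of its range as open. On the negative side, there is a Coulomb molecule whose density has no Kohn--Sham potential in $L^{3/2}(\R^3)+L^\infty(\R^3)$ \cite{OpenAI}. A general existence theorem must therefore admit more potentials than Lieb's class, and the size of the potential becomes a second question. We address both.

Let $\Omega$ be $\T^d$ or $\R^d$, and consider $N\geq2$ fermions of spin $\frac12$. Units are chosen such that
\[
H_0=-\Delta+W,\qquad W=\sum_{i<j}w(x_i-x_j),\qquad V=\sum_jv(x_j).
\]
The interaction is an even function $w\geq0$ that satisfies the first or both of the following conditions.
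\begin{enumerate}
\item[(W1)] $\int w|\psi|^2\leq C\|\psi\|_{H^1}^2$ for all $\psi\in H^1(\Omega)$.
\item[(W2)] The same bound holds for $w^2$, and $w$ is bounded outside every neighbourhood of $0$.
\end{enumerate}
Condition (W2) implies (W1). It holds for $w=0$ and, by Hardy's inequality, for the Coulomb interaction on $\R^3$ and on $\T^3$ (after adding a constant). The densities of finite kinetic energy form the set
\[
\densset=\{\rho\geq0\mid\sqrt\rho\in H^1(\Omega),\ \textstyle\int\rho=N\}.
\]
For $\rho\in\densset$ put
\[
b=\frac{\nabla\sqrt\rho}{\sqrt\rho},\qquad v_\rho=\frac{\Delta\sqrt\rho}{\sqrt\rho}=\nabla\cdot b+|b|^2 .
\]
This is the potential that would solve the problem for one particle. In general we give it a meaning through the form $\|(\nabla-b)\psi\|^2$ of $-\Delta+v_\rho$, with an infinite wall on $\{\rho=0\}$. Definition~\ref{def:form} makes this precise.

\mainbox{\begin{theorem}\label{th:main}
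Assume \textup{(W1)}. For every $\rho\in\densset$ there is a function $u\geq0$ with $\int u\rho<\infty$ such that
\[
v=v_\rho-u
\]
defines a self-adjoint Hamiltonian $H=H_0+V$ that is bounded below and has an ensemble ground state with density $\rho$. If $\log\rho\in H^1_\loc(\Omega)$, then $v$ is a distribution, $C_c^\infty$ is a form core of $H$, and $u$ is unique up to a constant.
\end{theorem}}

The set $\densset$ contains all $N$-representable densities, so the theorem leaves none of them out. The second result says that in physical dimensions the correction $u$ is bounded under mild hypotheses. All singularities of the potential can then be read off from $v_\rho$.

\mainbox{\begin{theorem}\label{th:reg}
Assume \textup{(W2)}. Let $\max\{2,d\}\leq p<\infty$, with $p>2$ if $d=2$. Let $\rho\in\densset$ satisfy $\log\rho\in W^{1,p}_\loc(U)$ on an open set $U\subset\Omega$. Then $u$ in Theorem~\ref{th:main} can be chosen with the following properties.
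\begin{enumerate}[(a)]
\item $u\in L^2_\loc(U)$.
\item If $d\leq3$ and $p>d$, then $u\in L^\infty_\loc(U)$. If moreover $U=\Omega$ and the $L^p$-norms of $b$ on unit balls are uniformly bounded, then $u\in L^\infty(\Omega)$.
\item If $w=0$, $U=\Omega=\T^d$ and $p>d$, then $u\in L^\infty(\T^d)$ in every dimension.
\end{enumerate}
\end{theorem}}

This yields representability by ordinary potentials.

\begin{corollary}\label{cor:Lp}
Assume that $d\leq3$ and \textup{(W2)} holds, or that $d$ is arbitrary and $w=0$.
\begin{enumerate}[(a)]
\item Let $\Omega=\T^d$ and $\max\{1,d/2\}<p<\infty$. A continuous, strictly positive $\rho\in\densset$ is an ensemble ground-state density of some $v\in L^p$ if and only if $\rho\in W^{2,p}$. For $w=0$, potentials in $L^p$ have no other ground-state densities.
\item For $d\leq3$, the potential in \textup{(a)} is smooth if and only if $\rho$ is smooth.
\item On $\T^3$, every $\rho\in\densset$ with $\log\rho\in W^{2,3/2}$ is represented by some $v\in L^{3/2}$.
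\item On $\R^3$, every continuous, strictly positive $\rho\in\densset$ with $v_\rho\in L^p+L^\infty$, $p>3/2$, is represented by some $v\in L^p+L^\infty$.
\end{enumerate}
\end{corollary}

The constrained-search functional $F$ over density matrices is not differentiable in Lieb's topology. Lammert \cite{Lammert07} proved this and proposed a Sobolev topology instead. Such a topology does give differentiability.

\begin{corollary}\label{cor:diff}
Assume \textup{(W2)}, and let $d<p<\infty$ and $p\geq2$. Then $F$ is continuously Fr\'echet differentiable on
$\vrepset=\{\rho\in W^{1,p}(\T^d)\mid\rho>0,\ \int\rho=N\}$,
and $F'(\rho)=-(v_\rho-u)$ modulo constants.
\end{corollary}

Several ideas in the proofs come from earlier work. For a given ground state, the splitting $v=v_\rho-u$ with $u\geq0$ is due to Levy, Perdew and Sahni \cite{LPS}, and its expression through the conditional amplitude $\Psi/\sqrt\rho$ appears in \cite{BBS}. We run this computation backwards to construct the potential. To do so we penalize the density constraint, in the spirit of \cite{ZMP,PCL}. The conditional amplitude takes values in a sphere and solves an equation of harmonic-map type. The combination of Bochner's formula with a stability inequality goes back, for such maps, to Schoen and Uhlenbeck \cite{SU}. It is central to the work of Karpukhin and Stern \cite{KaSt} on eigenvalue optimization, which also uses a Ginzburg--Landau approximation; see Vinokurov \cite{Vin} for infinite-dimensional spheres. The two main new steps here are Lemma~\ref{lem:stab}, which derives stability from the many-body ground-state property, and Theorem~\ref{th:L2}, which treats the energy of the other $N-1$ particles as one more derivative.

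Section~\ref{sec:setting} fixes the setting, and Section~\ref{sec:dens} approximates the density by smooth ones. The penalized problem is solved in Section~\ref{sec:pen}, and the penalty is removed in Section~\ref{sec:rep}. Self-adjointness and uniqueness follow in Section~\ref{sec:sa}, and regularity in Section~\ref{sec:reg}. Section~\ref{sec:concl} assembles the proofs of the results above and lists what remains open. Appendix~\ref{app} contains the remaining elliptic estimates for Corollary~\ref{cor:Lp}.

\section{Quadratic-form setting}\label{sec:setting}

Let $\HH_N=(L^2(\Omega)\otimes\C^2)^{\wedge N}$. We encode a density matrix $\Gamma=\sum_k|\Psi_k\rangle\langle\Psi_k|$ by the unit vector $\Psi=(\Psi_k)_k\in\HH_N\otimes\ell^2$, and call $\Psi$ a \emph{state}. Operators act on each component. An ensemble ground state is then simply a state of minimal energy. Singling out $x=x_1$, we regard a state as a map
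\[
\Psi:\Omega\to\KK=\C^2\otimes\HH_{N-1}\otimes\ell^2 .
\]
The symbols $|\cdot|$ and $(\cdot,\cdot)$ denote the norm and the real part of the inner product in all variables other than $x$. Thus $\rho_\Psi(x)=N|\Psi(x)|^2$. For a function $\Phi$ without symmetry, $\rho_\Phi$ is the sum of its one-particle marginals. We write $W_x=\sum_{j\geq2}w(x-x_j)$ and
\[
T(\Psi)=\sum_j\|\nabla_j\Psi\|^2,\qquad W(\Psi)=\|W^{1/2}\Psi\|^2,\qquad F(\rho)=\inf_{\Psi\mapsto\rho}\{T(\Psi)+W(\Psi)\}.
\]

\begin{lemma}\label{lem:basic}
\begin{enumerate}[(i)]
\item A state with $T(\Psi)<\infty$ has its density in $\densset$. Every $\rho\in\densset$ is the density of a state for which $T+W$ is bounded in terms of $\|\sqrt\rho\|_{H^1}$.
\item Let $T(\Psi_n)$ be bounded and let the densities be tight. After changing the encoding of the density matrices, a subsequence of $\Psi_n$ converges in norm and weakly in $H^1$. In particular, the infimum $F(\rho)$ is attained, and $F$ is lower semicontinuous in $L^1$.
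\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is \cite[Th.~1.1, 1.2]{Lieb}, together with $W\leq C(1+T)$. The orbitals used there are $\sqrt{\rho/N}\,e^{\mathrm ik\theta}$, where $\theta$ depends on one Cartesian coordinate and increases by $2\pi$. They also work on the torus, cf.\ \cite{SPR}. For (ii), Rellich's theorem gives a subsequence of $\Gamma_n$ that converges in trace norm. Fix an orthonormal basis $(e_k)$ of $\HH_N$ and take $\Psi_n=(\Gamma_n^{1/2}e_k)_k$. These vectors converge by the Powers--St{\o}rmer inequality $\|\Gamma^{1/2}-\Gamma'^{1/2}\|_2^2\leq\|\Gamma-\Gamma'\|_1$.
\end{proof}

From now on fix $\rho\in\densset$. Put $\omega=\sqrt{\rho/N}$, set $b=0$ on $\{\omega=0\}$, and let $D=\nabla-b$. Formally $D\psi=\omega\nabla(\psi/\omega)$ and $D^*D=-\Delta+v_\rho$.

\begin{definition}\label{def:form}
Let $Q_M$ be the space of $M$-particle functions $\Phi\in H^1$, of any symmetry, that vanish unless $\omega(x_j)>0$ for all $j$ and satisfy $\int|b|^2\rho_\Phi<\infty$. Its squared norm is $\|\Phi\|_{H^1}^2+\int|b|^2\rho_\Phi$. On $Q_M$ put
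\[
J(\Phi)=\sum_j\|D_j\Phi\|^2+W(\Phi),\qquad\EE_u(\Phi)=J(\Phi)-\int u\rho_\Phi .
\]
The \emph{Hamiltonian with potential $v_\rho-u$} is the operator associated with the closure of $\EE_u$ on the antisymmetric functions in $Q_N$, provided this form is finite, bounded below and closable. It acts on the functions in $\HH_N$ supported in $\{\rho>0\}^N$, which is all of $\HH_N$ if $\rho>0$ a.e. We call $\Phi\in Q_M$ \emph{dominated} if $\rho_\Phi\leq C\rho$ for some $C$.
\end{definition}

The domain is dense because $Q_N$ contains $\Theta\,C_c^\infty$, where $\Theta=\prod_j\omega(x_j)$. Expanding the square gives
\begin{equation}\label{eq:expand}
\EE_u(\Phi)=T(\Phi)+W(\Phi)+\int\big(-b\cdot\nabla\rho_\Phi+|b|^2\rho_\Phi-u\rho_\Phi\big).
\end{equation}
The last integral is the usual pairing $\langle v_\rho-u,\rho_\Phi\rangle$. On states with density $\rho$ we have $J=T+W-\|\nabla\sqrt\rho\|^2$, so there $J$ and $T+W$ have the same minimizers.

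\begin{lemma}\label{lem:core}
Dominated functions are dense in $Q_M$. If $\log\rho\in H^1_\loc$, so is $C_c^\infty$. Both statements also hold within the antisymmetric functions.
\end{lemma}

\begin{proof}
Project the value of $\Phi$ at each point of $\Omega^M$ onto the ball of radius $k\Theta$. The result is dominated. It agrees with $\Phi$ on sets that increase to a set of full measure, and its gradient is bounded pointwise by the $L^2$-function $|\nabla\Phi|+\sum_j|b(x_j)\Phi|$. Dominated convergence proves the first claim. For the second, keep finitely many components, cut off in space, truncate at a constant height and mollify. The last step converges boundedly a.e., which suffices since $|b|^2\in L^1_\loc$. All steps preserve antisymmetry.
\end{proof}

\section{Approximating densities}\label{sec:dens}

\begin{lemma}\label{lem:approx}
There are smooth functions $\omega_n>0$ with $\|\omega_n\|=1$ and $\omega_n\to\omega$ in $H^1$ and a.e., such that $b_n=\nabla\omega_n/\omega_n$ is bounded for each $n$. If $\log\rho\in W^{1,p}_\loc(U)$ with $p<\infty$, we can also arrange that $b_n\to b$ in $L^p_\loc(U)$.
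\end{lemma}

\begin{proof}
On $\R^d$ let $\sigma=\exp(-\sqrt{1+|x|^2})$ and let $\chi_k$ be the usual cutoffs at radius $k$. On the torus let $\sigma=\chi_k=1$. The functions $\tilde\omega_k=\max\{\chi_k\min\{\omega,k\},\sigma/k\}$ converge to $\omega$ in $H^1$. Their logarithmic gradients converge to $b$ in $L^p_\loc(U)$ by dominated convergence. The function $\log(k\tilde\omega_k/\sigma)$ is bounded, compactly supported and in $H^1$. Mollify it, undo the logarithm, normalize, and take a diagonal sequence.
\end{proof}

We write $\mathrm d\mu_n=\omega_n^2\dd x$, which is a probability measure, and define $D_n$ and $J_n$ with $b_n$ in place of $b$. The form $J_n$ is closed on $H^1$. The next lemma transfers trial functions from $\omega$ to $\omega_n$.

\begin{lemma}\label{lem:transfer}
Let $\Phi\in Q_M$ be dominated. Put $\kappa_n=\omega_n/\max\{\omega_n,\omega\}$ and $\Phi^{(n)}=\Phi\prod_j\kappa_n(x_j)$. Then $\Phi^{(n)}\in H^1$, $\Phi^{(n)}\to\Phi$ in norm, and $J_n(\Phi^{(n)})\to J(\Phi)$. On $\{\omega>0\}$, the functions $\rho_{\Phi^{(n)}}/\omega_n^2$ are at most $\rho_\Phi/\omega^2$ and converge to it a.e.
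\end{lemma}

\begin{proof}
We have $\kappa_n\leq\min\{1,\omega_n/\omega\}$, $\kappa_n\to1$ a.e., and $|\nabla\kappa_n|\leq|b_n|+|b|$. Only the convergence of the gradient terms needs comment. On $\{\omega>0\}$,
\[
D_n(\kappa_n\psi)=\kappa_nD\psi+1_{\{\omega\leq\omega_n\}}(b-b_n)\psi .
\]
Since $\Phi$ is dominated, the squared norm of the last term is at most a constant times
\[
\int_{0<\omega\leq\omega_n}\Big|\nabla\omega-\frac{\omega}{\omega_n}\nabla\omega_n\Big|^2,
\]
and this tends to $0$.
\end{proof}

\section{Penalized formulation of the constrained search}\label{sec:pen}

Fix $n$ and $\Lambda=\Lambda_n\geq1$. For a state $\Psi$ put $f=\Psi/\omega_n$ and $s=|f|^2$, so that $\int s\dd\mu_n=1$. We minimize
\begin{equation}\label{eq:pen}
J_n(\Psi)+\frac{N\Lambda}2\int(s-1)^2\dd\mu_n
\end{equation}
over all states. Given a function $u_n$, let $H^{(n)}_M$ be the operator on $\HH_M$ with form $J_n(\Phi)-\int u_n\rho_\Phi$.

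\begin{lemma}\label{lem:pen}
The functional \eqref{eq:pen} has a minimizer $\Psi_n$. For every minimizer there is $a\geq1$ such that $s\leq a$ and the following holds with $u_n=\Lambda(a-s)$. The state $\Psi_n$ is a ground state of $H^{(n)}_N$, its energy $E_n$ equals $\inf\sigma(H^{(n)}_{N-1})$, and with $B=H^{(n)}_{N-1}-E_n\geq0$ we have, weakly,
\begin{equation}\label{eq:GL}
-\Delta f-2b_n\cdot\nabla f+(B+W_x)f=u_nf .
\end{equation}
\end{lemma}

\begin{proof}
Along a minimizing sequence the kinetic energy is bounded. The densities are tight because $s$ is bounded in $L^2(\mu_n)$. Lemma~\ref{lem:basic} and Fatou's lemma give a minimizer. Mixing its density matrix with that of a state $\Phi\in C_c^\infty$ and differentiating in the mixing parameter yields
\[
J_n(\Phi)+\Lambda\int s\rho_\Phi\geq J_n(\Psi_n)+\Lambda\int s\rho_{\Psi_n}.
\]
The form on the left is closed on its maximal domain. Since $0\leq s\in L^1_\loc$, it has $C_c^\infty$ as a core, by the argument of Lemma~\ref{lem:core}. Hence $\Psi_n$ is a ground state of $H_N^{(n)}$ for every choice of $a\in\R$. Raising $a$ by $t$ lowers $H^{(n)}_M$ by $M\Lambda t$, so one choice of $a$ makes the lowest energies for $M=N$ and $M=N-1$ equal.

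The form commutes with the antisymmetrizer. The Schr\"odinger equation may therefore be tested with functions $\omega_n\xi$ that have no symmetry involving $x_1$. This gives
\begin{equation}\label{eq:weak}
\int\big[(\nabla\xi,\nabla f)+(\xi,(B+W_x-u_n)f)\big]\dd\mu_n=0,
\end{equation}
which is the weak form of \eqref{eq:GL}. Take $r>0$ with $r^2>a$, and $\xi=\theta f$ with $\theta=(1-r/|f|)_+$. Then $(\nabla\xi,\nabla f)\geq0$ and $B+W_x\geq0$, so $\int\theta u_ns\dd\mu_n\geq0$. But $u_n<0$ wherever $\theta>0$, hence $|f|\leq r$. Since $\int s\dd\mu_n=1$, it follows that $a\geq1$ and $s\leq a$.
\end{proof}

In particular $u_n$ is bounded and non-negative. The next lemma bounds it independently of the strength of the penalty.

\begin{lemma}\label{lem:stab}
For any choice of $\Lambda_n\geq1$ and of minimizers there is a constant $K$ such that, for large $n$, we have $\int u_n\dd\mu_n\leq K$, $|E_n|\leq K$, $a\leq1+K$, and
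\begin{equation}\label{eq:stab}
\int u_n|\psi|^2\leq\|D_n\psi\|^2+K\|\psi\|^2\qquad\text{for all }\psi\in H^1(\Omega).
\end{equation}
\end{lemma}

\begin{proof}
Constants in this proof do not depend on $n$. Put $\bar u=\int u_n\dd\mu_n=\Lambda(a-1)$. Then
\[
\int u_ns\dd\mu_n=\bar u-\Lambda\int(s-1)^2\dd\mu_n\leq\bar u,
\]
and $J_n\geq0$ gives $E_n\geq-N\bar u$.

Let $\phi\in C_c^\infty$ be real and put $\phi_n=\phi-\int\phi\dd\mu_n$. For a fixed small $t>0$, the densities $N\omega_n^2(1\pm t\phi_n)$ have square roots that are bounded in $H^1$. By Lemma~\ref{lem:basic} they belong to states with $J_n\leq C$; note that $\int|b_n|^2\omega_n^2$ is bounded. Using these as trial states,
\[
-N\bar u\leq E_n\leq C-N\bar u\mp Nt\int u_n\phi_n\dd\mu_n .
\]
We conclude that
\begin{equation}\label{eq:flat}
E_n\leq C-N\bar u,\qquad\Big|\int(u_n-\bar u)\phi\dd\mu_n\Big|\leq C_\phi .
\end{equation}

Write $h_n(\psi)=\|D_n\psi\|^2-\int u_n|\psi|^2$. Fix real $\phi_1,\dots,\phi_N\in C_c^\infty$ such that the $\omega\phi_i$ are linearly independent, and let $X_n$ be the span of the $\omega_n\phi_i$. For large $n$, unit vectors $\chi\in X_n$ have bounded coefficients. Applying \eqref{eq:flat} to the products $\phi_i\phi_j$, we get
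\[
\|\chi\|_{H^1}\leq C,\qquad h_n(\chi)\leq C-\bar u .
\]

Now let $\psi\in H^1$ be any unit vector. Choose orthonormal $\chi_1,\dots,\chi_{N-1}\in X_n$ orthogonal to $\psi$, and put $\chi_N=\psi$. The Slater determinant of these orbitals, all with spin up, has interaction energy at most
\[
2\sum_{i<j}\iint w(x-y)|\chi_i(x)|^2|\chi_j(y)|^2\dd x\dd y\leq C .
\]
Here (W1) is applied to $\chi_i$ with $i<N$, so $C$ does not depend on $\psi$. Therefore
\[
-N\bar u\leq E_n\leq h_n(\psi)+C-(N-1)\bar u,
\]
that is, $h_n\geq-\bar u-C$. Since $E_n$ is also the lowest energy of $N-1$ particles and $W\geq0$, this implies $E_n\geq-(N-1)(\bar u+C)$. Comparison with the first bound in \eqref{eq:flat} gives $\bar u\leq C$, and all claims follow.
\end{proof}

\section{\texorpdfstring{$v$}{v}-representing potentials from weak limits}\label{sec:rep}

\begin{theorem}\label{th:limit}
For a suitable choice of $\Lambda_n\to\infty$ and along a subsequence, $\Psi_n$ converges to a state $\Psi\mapsto\rho$, and $u_n\omega_n^2\rightharpoonup u\omega^2$ weakly in $L^1$ for some function $u\geq0$. Moreover,
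\begin{equation}\label{eq:stablim}
\int u|\psi|^2\leq\|D\psi\|^2+K\|\psi\|^2\qquad\text{for all }\psi\in Q_1,
\end{equation}
and $\Psi$ minimizes $\EE_u$ among all states in $Q_N$.
\end{theorem}

\begin{proof}
\emph{Convergence of the states.} Let $\Psi_*$ minimize $J$ among the states with density $\rho$. Let $s_n^*$ be the function $s$ of the normalized state $\Psi_*^{(n)}/\|\Psi_*^{(n)}\|$. By Lemma~\ref{lem:transfer}, $s_n^*\leq1+o(1)$ uniformly. Since $s_n^*$ has mean $1$, the numbers $\delta_n=\int(s_n^*-1)^2\dd\mu_n$ tend to $0$. Choose $\Lambda_n\to\infty$ with $\Lambda_n\delta_n\to0$. The minimizers $\Psi_n=\omega_nf_n$, with $s_n=|f_n|^2$, then satisfy
\begin{equation}\label{eq:limsup}
\limsup_{n\to\infty}\Big(J_n(\Psi_n)+\frac{N\Lambda_n}2\int(s_n-1)^2\dd\mu_n\Big)\leq J(\Psi_*).
\end{equation}
Hence $\rho_{\Psi_n}\to\rho$ in $L^1$. As $|b_n\Psi_n|\leq\sqrt{1+K}\,|\nabla\omega_n|$, the kinetic energies are bounded. By Lemma~\ref{lem:basic} we may assume that $\Psi_n\to\Psi$ in norm, for a.e.\ $x$, and weakly in $H^1$, and then $\Psi\mapsto\rho$.

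Since $\nabla\omega=0$ a.e.\ on $\{\omega=0\}$, dominated convergence gives $b_n\Psi_n=(\nabla\omega_n)f_n\to b\Psi$ in $L^2$. So $D_{n,j}\Psi_n\rightharpoonup D_j\Psi$ and $W^{1/2}\Psi_n\rightharpoonup W^{1/2}\Psi$. Because $J(\Psi)\geq J(\Psi_*)$, inequality \eqref{eq:limsup} forces these limits to be strong, and it forces $\Lambda_n\int(s_n-1)^2\dd\mu_n\to0$. Using $u_n=\int u_n\dd\mu_n-\Lambda_n(s_n-1)$, we obtain
\begin{equation}\label{eq:us}
\int u_n|s_n-1|\dd\mu_n\to0 .
\end{equation}

\emph{Convergence of the potentials.} The functions
\[
\tau_n(x)=\sum_j|D_{n,j}\Psi_n(x)|^2+|W^{1/2}\Psi_n(x)|^2+K|\Psi_n(x)|^2
\]
converge in $L^1$ to a function that vanishes a.e.\ on $\{\omega=0\}$. Since $u_n\geq0$ and $|E_n|\leq K$,
\[
\omega_n^2\big(|\nabla f_n|^2+(f_n,(B+W_x)f_n)\big)\leq\tau_n .
\]
Test \eqref{eq:weak} with $\xi=\beta(u_n)f_n$, where $\beta$ is Lipschitz, non-decreasing, equal to $0$ below $M$ and equal to $1$ above $2M$. The term containing $\beta'$ is $-\beta'(u_n)|\nabla u_n|^2/(2\Lambda_n)\leq0$. Hence
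\[
\int_{u_n>2M}u_ns_n\dd\mu_n\leq\int_{u_n>M}\tau_n\dd x .
\]
Also $\int_{u_n>M}\omega^2\leq K/M+o(1)$. Together with \eqref{eq:us} this shows
\[
\lim_{M\to\infty}\limsup_{n\to\infty}\int_{u_n>2M}u_n\omega_n^2\dd x=0 .
\]
On the remaining set $u_n\omega_n^2\leq2M\omega_n^2$, and $\omega_n^2\to\omega^2$ in $L^1$. By the Dunford--Pettis theorem, a subsequence of $u_n\omega_n^2$ converges weakly in $L^1$. The limit vanishes on $\{\omega=0\}$, so it has the form $u\omega^2$. Egorov's theorem now gives
\begin{equation}\label{eq:product}
\int u_nr_n\dd\mu_n\to\int ur\,\omega^2\dd x
\end{equation}
whenever the $r_n$ are uniformly bounded and converge to $r$ a.e.\ on $\{\omega>0\}$.

\emph{The ground-state property.} By \eqref{eq:us} and \eqref{eq:product},
\[
E_n=J_n(\Psi_n)-N\int u_ns_n\dd\mu_n\to\EE_u(\Psi)=:E .
\]
For a dominated antisymmetric $\Phi\in Q_N$ we have $J_n(\Phi^{(n)})-\int u_n\rho_{\Phi^{(n)}}\geq E_n\|\Phi^{(n)}\|^2$. Lemma~\ref{lem:transfer} and \eqref{eq:product} give $\EE_u(\Phi)\geq E\|\Phi\|^2$ in the limit. In the same way \eqref{eq:stab} gives \eqref{eq:stablim} for dominated $\psi$. By Lemma~\ref{lem:core} and Fatou's lemma, \eqref{eq:stablim} extends to $Q_1$. It follows that $\EE_u$ is continuous on $Q_N$, so the lower bound extends to all antisymmetric $\Phi\in Q_N$.
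\end{proof}

\section{Self-adjointness and uniqueness}\label{sec:sa}

The relative bound in \eqref{eq:stablim} is $1$, so the KLMN theorem does not apply. The integrability of $u\rho$ takes its place.

\begin{lemma}\label{lem:closable}
If $u\geq0$ satisfies \eqref{eq:stablim}, then $\EE_u$ is bounded below and closable on $Q_M$ for every $M$.
\end{lemma}

\begin{proof}
A sum of closable forms that are bounded below is closable. So it suffices to treat $h(\psi)=\|D\psi\|^2-\int u|\psi|^2$ on $Q_1$.

The operator $D$ is closable in $L^2(\{\omega>0\})$. Indeed, for smooth compactly supported vector fields $X$,
\[
\int D\psi\cdot\omega X=-\int\psi\,(2\nabla\omega\cdot X+\omega\nabla\cdot X),
\]
so $D^*$ is densely defined. Let $L$ be the operator of the closure of $\|D\psi\|^2$. By the chain rule, this form does not increase when $\psi$ is replaced by $|\psi|$ or by its projection onto $\{|\psi|\leq k\omega\}$. By the Beurling--Deny criterion \cite[Sec.~1.3]{Davies}, $e^{-tL}$ preserves the bound $|\psi|\leq k\omega$. By \eqref{eq:stablim}, $h$ extends continuously to the form domain of $L$.

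Put $\|\psi\|_h^2=h(\psi)+(K+1)\|\psi\|^2$. Since $\omega\in Q_1$ and $D\omega=0$, the Cauchy--Schwarz inequality gives
\[
\int u\,\omega|\psi|=-h(\omega,|\psi|)\leq C\||\psi|\|_h\leq C\|\psi\|_h .
\]
Let $\psi_k\in Q_1$ be Cauchy for $\|\cdot\|_h$ with $\psi_k\to0$ in $L^2$. Then $u\omega\psi_k$ is Cauchy in $L^1$, and its limit must be $0$. Take $\chi=e^{-tL}\chi_0$ with $t>0$ and $\chi_0$ dominated. Then $|\chi|\leq C\omega$ and
\[
h(\chi,\psi_k)=\langle L\chi,\psi_k\rangle-\int u\bar\chi\psi_k\to0 .
\]
Such $\chi$ are dense for $\|\cdot\|_h$. Hence the Cauchy sequence $\psi_k$ satisfies $\|\psi_k\|_h\to0$.
\end{proof}

Uniqueness does not require unique continuation \cite{Garrigue18} here. The idea of using positivity of the density instead is due to Lammert \cite{Lammert18}; see also \cite{Cances}.

\begin{lemma}\label{lem:unique}
Let $\log\rho\in H^1_\loc(\Omega)$, and let $u,u'$ be real functions with $u\rho,u'\rho\in L^1$. Suppose that each of $\EE_u$ and $\EE_{u'}$ attains its minimum over dominated states at a state with density $\rho$. Then $u-u'$ is constant.
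\end{lemma}

\begin{proof}
A minimizer $\Psi$ for $F(\rho)$ minimizes both forms. Vary it as $(1+t\phi)\Psi$, with $\phi\in C_c^\infty(\Omega^N)$ real and symmetric, and subtract the two first-order conditions. With $\delta=u-u'$, this gives a constant $c$ such that
\[
\Big(\sum_j\delta(x_j)-c\Big)\Psi=0\quad\text{a.e.}
\]
For $t\in\R$ let $\Pi_t$ be the projection in $\KK$ that multiplies by the indicator function of $\{c-\sum_{j\geq2}\delta(x_j)\leq t\}$. It does not depend on $x$, and $\Pi_t\Psi(x)=1_{\{\delta(x)\leq t\}}\Psi(x)$. Therefore $\omega1_{\{\delta\leq t\}}=|\Pi_t\Psi|$ lies in $H^1(\Omega)$. On almost every line parallel to a coordinate axis, this function is continuous, and $\omega$ is continuous and positive. So $1_{\{\delta\leq t\}}$ is constant on these lines, and hence a.e.\ on $\Omega$. As $t$ is arbitrary, $\delta$ is constant.
\end{proof}

\section{Regularity of the potential}\label{sec:reg}

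In this section we assume the hypotheses of Theorem~\ref{th:reg}, and that $b_n\to b$ in $L^p_\loc(U)$. By Sobolev's inequality, for every compact subset of $U$ and every $\eps>0$,
\begin{equation}\label{eq:small}
\|b_n\psi\|^2\leq\eps\|\nabla\psi\|^2+C_\eps\|\psi\|^2
\end{equation}
for all $\psi$ supported in that set, uniformly in $n$. For $p>d$, the constant $C_\eps$ depends on $b_n$ only through a bound on its $L^p$-norm there.

\begin{theorem}\label{th:L2}
For any choice of $\Lambda_n\geq1$ and of minimizers, the sequence $u_n$ is bounded in $L^2_\loc(U)$.
\end{theorem}

\begin{proof}
We drop the index $n$. Integrals are taken with respect to Lebesgue measure, and constants do not depend on $n$. Write \eqref{eq:GL} as
\begin{equation}\label{eq:S}
-\Delta f+Bf=uf+S,\qquad S=2b\cdot\nabla f-W_xf .
\end{equation}
For fixed $n$ the right side is in $L^2_\loc$, by (W2) applied in the variable $x$. Fix $\zeta\in C_c^\infty(U)$ with $0\leq\zeta\leq1$. The Fourier transform and the spectral theorem for $B\geq0$ give
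\begin{equation}\label{eq:plancherel}
\|(-\Delta+B)(\zeta f)\|^2=\|\nabla^2(\zeta f)\|^2+2\|\nabla B^{1/2}(\zeta f)\|^2+\|B\zeta f\|^2<\infty .
\end{equation}
Define
\[
G=\Big(\nabla f,\ B^{1/2}f,\ \frac u{2\sqrt\Lambda}\Big),\qquad g=|G|,\qquad e=|\nabla f|^2+|B^{1/2}f|^2 .
\]
Then $G\in H^1_\loc$ and $g^2=e+u^2/(4\Lambda)$. Let $R_i=\partial_iG-(\partial_ig)G/g$ be the part of $\partial_iG$ orthogonal to $G$. On $\{g=0\}$, where $\nabla G=0$ a.e., put $R_i=0$. Thus $|\nabla g|^2=|\nabla G|^2-|R|^2$. Finally, set
\[
Y^2=\int\zeta^2\big(u^2+|\nabla G|^2+|Bf|^2\big),\qquad
Z^2=\int\zeta^2\Big(|R|^2+|Bf|^2+\frac{|\nabla u|^2}{4\Lambda}+\frac{u^3}{4\Lambda}\Big).
\]
Both are finite. We write $\RR$ for any term with $|\RR|\leq\eps Y^2+C_\eps$ for every $\eps>0$.

\emph{Step 1: lower-order terms.} Let $\eta\in C_c^\infty(U)$ equal $1$ on the support of $\zeta$. Inequality \eqref{eq:stab} gives $\int\eta^2u\leq C$. Test \eqref{eq:S} with $\eta^2f$ and use $s\leq1+K$, $W_x\geq0$ and the local $L^2$-bound on $b$. This gives $\int\eta^2e\leq C$. Since $u^2/\Lambda\leq au$, we obtain $\int\eta^2g^2\leq C$. By (W2), $\|\zeta W_xf\|\leq C\|\zeta f\|_{H^1}\leq C$. By \eqref{eq:small}, $\|b\zeta g\|^2=\RR$. Hence $\|\zeta S\|^2=\RR$, and so $(1+Y)\|\zeta S\|=\RR$ as well.

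\emph{Step 2: two identities and stability.} Test \eqref{eq:S} with $\zeta^2uf$ and use $2(f,\nabla f)=\nabla s=-\nabla u/\Lambda$. The term containing $\nabla\zeta$ is $O(Y)$, because $u|\nabla u|/\Lambda\leq4g|\nabla G|$. We get
\begin{equation}\label{eq:I1}
\int\zeta^2ue=\int\zeta^2\Big(u^2s+\frac{|\nabla u|^2}{2\Lambda}\Big)+\RR .
\end{equation}
Next insert \eqref{eq:S} into \eqref{eq:plancherel}. All terms with a derivative on $\zeta$ are bounded in $L^2$ by Step~1, so
\begin{equation}\label{eq:I2}
\int\zeta^2u^2s=\int\zeta^2\big(|\nabla^2f|^2+2|\nabla B^{1/2}f|^2+|Bf|^2\big)+\RR .
\end{equation}
Finally, \eqref{eq:stab} with $\psi=\zeta g$ gives $\int\zeta^2ug^2\leq\int\zeta^2|\nabla g|^2+\RR$. Written out, this is
\begin{equation}\label{eq:I3}
\int\zeta^2\Big(ue+\frac{u^3}{4\Lambda}\Big)\leq\int\zeta^2\Big(|\nabla^2f|^2+|\nabla B^{1/2}f|^2+\frac{|\nabla u|^2}{4\Lambda}-|R|^2\Big)+\RR .
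\end{equation}
Use \eqref{eq:I1} on the left of \eqref{eq:I3} and \eqref{eq:I2} on the right. The integral of $\zeta^2u^2s$ cancels, and what remains implies
\begin{equation}\label{eq:Z}
Z^2\leq\RR .
\end{equation}

\emph{Step 3: $Z$ controls $Y$.} Let $R_{ii}$ be the component of $R_i$ in the slot of $\partial_if$. On $\{g>0\}$,
\[
(f,\Delta f)=\sum_i(f,R_{ii})+\frac{\nabla g\cdot\nabla s}{2g}.
\]
By \eqref{eq:S}, $us=(f,-\Delta f+Bf-S)$. Multiply by $u$, and use $u\leq2\sqrt\Lambda\,g$ and $\nabla s=-\nabla u/\Lambda$. This gives
\[
u^2s\leq Cu\big(|R|+|Bf|+|S|\big)+|\nabla g|\,\frac{|\nabla u|}{\sqrt\Lambda},
\]
which is trivially true on $\{g=0\}$ too. Hence $\int\zeta^2u^2s\leq CYZ+\RR$. On the other hand, $u^2\leq au^2=u^2s+u^3/\Lambda$. Together with \eqref{eq:I2}, this yields
\[
Y^2\leq2\int\zeta^2u^2s+5Z^2+\RR\leq CYZ+5Z^2+\RR .
\]
By \eqref{eq:Z} the right side is at most $\frac12Y^2+C$. Thus $Y\leq C$.
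\end{proof}

Since $\omega_n\to\omega>0$ a.e.\ in $U$, every weak $L^2_\loc(U)$-limit of $u_n$ agrees with the function $u$ of Theorem~\ref{th:limit}. So $u\in L^2_\loc(U)$. For $d\leq3$ this is subcritical, and the following lemma improves it.

\begin{lemma}\label{lem:smoothing}
Let $A\geq1$ be self-adjoint on $\KK$. Let $\xi:U\to\KK$ be such that $\gamma=|\nabla\xi|+|A^{1/2}\xi|\in L^2_\loc(U)$. Suppose that $\gamma$ and $(-\Delta+A)\xi$, taken in the weak sense, are in $L^r_\loc(U)$ for some $r\geq1$. Then $\gamma\in L^m_\loc(U)$ for all $1\leq m\leq\infty$ with $1/m>1/r-1/d$. The corresponding estimate does not depend on $A$.
\end{lemma}

\begin{proof}
For a cutoff $\zeta$, the function $\Xi=(-\Delta+A)(\zeta\xi)$ is compactly supported and lies in $L^r$. Let $P_t$ be the heat kernel of $\Omega$. Taking Fourier transforms shows that $\zeta\xi=\int_0^\infty e^{-tA}P_t*\Xi\dd t$. Since $\|A^{1/2}e^{-tA}\|\leq t^{-1/2}e^{-t/2}$,
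\[
|\nabla(\zeta\xi)|+|A^{1/2}\zeta\xi|\leq k*|\Xi|,\qquad k=\int_0^\infty e^{-t/2}\big(|\nabla P_t|+t^{-1/2}P_t\big)\dd t .
\]
The kernel $k$ lies in $L^l$ whenever $0\leq1-1/l<1/d$. Apply Young's inequality.
\end{proof}

\begin{theorem}\label{th:bounded}
If $d\leq3$ and $p>d$, then $u\in L^\infty_\loc(U)$. The bound on a ball depends only on $K$, $N$, $w$, $p$, $d$, and on the $L^p$-norm of $b$ on a larger concentric ball in $U$ and the two radii.
\end{theorem}

\begin{proof}
Here $\omega$ is continuous and positive on $U$. Let $\Psi$ and $E$ be as in Theorem~\ref{th:limit} and its proof, and put $f=\Psi/\omega$, so that $|f|=1$. Let $H_{N-1}$ be the operator of the closure of $\EE_u$ for $N-1$ fermions. Put $A=H_{N-1}+(N-1)K+1\geq1$ and $c=E+(N-1)K+1$. Test the Schr\"odinger equation with $\phi(x)\omega(x)^{-1}\Xi$, where $\phi\in C_c^\infty(U)$ and $\Xi\in\KK$ has components in $Q_{N-1}$. Test it also with $\phi\omega^{-2}\Psi$. On $U$ we obtain
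\begin{align}
(-\Delta+A)f&=(u+c)f+2b\cdot\nabla f-W_xf,\label{eq:limeq}\\
u+c&=|\nabla f|^2+|A^{1/2}f|^2+(f,W_xf).\label{eq:uformula}
\end{align}
Put $\gamma=|\nabla f|+|A^{1/2}f|\geq1$. By \eqref{eq:uformula} and $u\in L^2_\loc$, we have $\gamma\in L^4_\loc(U)$.

We claim that $|W_xf|\leq C\gamma$ on any compact subset of $U$. Take a Lipschitz partition $\chi^2+\tilde\chi^2=1$, with $\chi$ compactly supported in $U$ and equal to $1$ near that subset. On the support of $\chi$, both $|b|^2$ and $u\in L^2$ are form bounded with relative bound $0$, because $d\leq3$. The localization formula and \eqref{eq:stablim} give, for the form $h$ of Lemma~\ref{lem:closable},
\[
h(\psi)\geq h(\chi\psi)+h(\tilde\chi\psi)-C\|\psi\|^2\geq\tfrac12\|\nabla(\chi\psi)\|^2-C\|\psi\|^2 .
\]
Hence $|\nabla_j(\chi(x_j)f)|\leq C|A^{1/2}f|$ for $j\geq2$. By (W2), this bounds $|w(x-x_j)\chi(x_j)f|$, while $w(x-x_j)(1-\chi(x_j))$ is a bounded function. The claim follows.

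By \eqref{eq:uformula} we now have $u+c\leq C\gamma^2$ locally. So the right side of \eqref{eq:limeq} is locally bounded by $C(\gamma^2+|b|\gamma)$. If $\gamma\in L^m_\loc$ with $m\geq4$, then Lemma~\ref{lem:smoothing} lowers $1/m$ by any amount less than
\[
\frac1d-\max\Big\{\frac14,\frac1p\Big\}>0 .
\]
After finitely many steps $\gamma$ is locally bounded, and therefore so is $u$. All constants here and in Theorem~\ref{th:L2} have the stated dependence.
\end{proof}

Without interaction the lowest orbital is occupied and positive. This plays the role of the hemisphere condition for harmonic maps \cite{HKW}, and it removes the restriction on the dimension.

\begin{theorem}\label{th:free}
If $w=0$, $U=\Omega=\T^d$ and $p>d$, then $u\in L^\infty$.
\end{theorem}

\begin{proof}
Now $\omega_n\to\omega>0$ uniformly. Let $\lambda_1<\lambda_2\leq\dots$ be the eigenvalues of $D_n^*D_n-u_n$, so that $\lambda_1\geq-K$. The lowest energies of $N$ and $N-1$ particles agree, which means that the highest occupied level is $0$. For a suitable orthonormal eigenbasis $(\varphi_i)$,
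\[
Ns_n\omega_n^2=\sum_{\lambda_i\leq0}\nu_i|\varphi_i|^2,\qquad0\leq\nu_i\leq2,\quad\nu_1=2 .
\]
Thus $0<\varphi_1\leq C$. The function $\xi=\varphi_1/\omega_n$ satisfies $-\nabla\cdot(\omega_n^2\nabla\xi)+K\omega_n^2\xi\geq0$. The weak Harnack inequality \cite[Th.~8.18]{GT} and $\|\varphi_1\|=1$ give $\varphi_1\geq c>0$, uniformly in $n$.

The quotients $\eta_i=\varphi_i/\varphi_1$ with $\lambda_i\leq0$ are orthonormal in $L^2(\varphi_1^2\dd x)$ and solve the uniformly elliptic equations
\begin{equation}\label{eq:eta}
-\nabla\cdot(\varphi_1^2\nabla\eta_i)=(\lambda_i-\lambda_1)\varphi_1^2\eta_i,\qquad0\leq\lambda_i-\lambda_1\leq K .
\end{equation}
By the min-max principle their number is bounded. By the De Giorgi--Nash theorem \cite[Th.~8.24]{GT} they are bounded in $C^\alpha$ for some $\alpha>0$. Pass to a subsequence along which all $\lambda_i$, $\nu_i$ and $\eta_i$ converge, and keep the same names for the limits. Then $\varphi_1^2$ converges boundedly a.e.\ to $\rho/\sum_i\nu_i|\eta_i|^2$, which is H\"older continuous. Equation \eqref{eq:eta} persists in the limit, so $\eta_i\in C^1$ by Schauder theory \cite[Sec.~8.11]{GT}.

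The functions $t_i=\sqrt{\nu_i/N}\,\varphi_i/\omega_n$ are uniformly bounded and solve $-\nabla\cdot(\omega_n^2\nabla t_i)=(u_n+\lambda_i)\omega_n^2t_i$. They are therefore bounded in $H^1$, and by \eqref{eq:product} these equations also persist. In the limit,
\[
t_i=\frac{\sqrt{\nu_i}\,\eta_i}{(\sum_j\nu_j|\eta_j|^2)^{1/2}}\in C^1,\qquad\sum_i|t_i|^2=1 .
\]
Multiplying by $\bar t_i$ and summing gives $u=\sum_i(|\nabla t_i|^2-\lambda_i|t_i|^2)\in L^\infty$.
\end{proof}

\section{Conclusions and outlook}\label{sec:concl}

We can now prove the statements made in the introduction.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Take $u$ and $\Psi$ from Theorem~\ref{th:limit}. By Lemma~\ref{lem:closable}, the form $\EE_u$ defines a self-adjoint operator $H$. The bound $\EE_u(\Phi)\geq E\|\Phi\|^2$ passes to the closure, and $\Psi$ attains it. So every non-zero component of $\Psi$ is a ground state of $H$, and the corresponding density matrix has density $\rho$.

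If $\log\rho\in H^1_\loc$, then $b\in L^2_\loc$, and \eqref{eq:stablim} gives $u\in L^1_\loc$. Hence $v=\nabla\cdot b+|b|^2-u$ is a distribution. By \eqref{eq:expand}, $\EE_u$ is the form of $H_0+V$ on $C_c^\infty$, which is a core by Lemma~\ref{lem:core}. Uniqueness is Lemma~\ref{lem:unique}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:reg}]
Choose $\omega_n$ as in the second part of Lemma~\ref{lem:approx}. Parts (a), (b) and (c) are then Theorems~\ref{th:L2}, \ref{th:bounded} and \ref{th:free}, respectively.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Lp}]
In each case below the potential is form bounded with relative bound $0$. The usual Hamiltonian then has $C_c^\infty$ as a form core, so it coincides with that of Theorem~\ref{th:main}.

(a) If $\rho\in W^{2,p}$ is strictly positive, then $b\in L^{2p}$ and $v_\rho\in L^p$, where $2p>\max\{2,d\}$. By Theorem~\ref{th:reg}, $u$ is bounded, so $v\in L^p$. The converse is Lemma~\ref{lem:converse}. For $w=0$, every ground-state density is at least twice the square of the lowest orbital, which is continuous and strictly positive.

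(b) This is Lemma~\ref{lem:smooth}.

(c) Here $b\in W^{1,3/2}\subset L^3$, so $v_\rho\in L^{3/2}$. Theorem~\ref{th:reg}(a) gives $u\in L^2$.

(d) We may assume $p<3$. Harnack's inequality and the interior $W^{2,p}$-estimate for $-\Delta\omega+v_\rho\omega=0$ bound the $W^{2,p}$-norm of $\omega$ on any unit ball by a fixed multiple of its infimum there. Hence $b$ is uniformly bounded in $L^r$ on unit balls for some $r>3$. Theorem~\ref{th:reg}(b) gives $u\in L^\infty(\R^3)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:diff}]
For $\rho\in\vrepset$ we have $Q_N=H^1$ and $u\in L^2$. Hence $v=v_\rho-u$ lies in $(W^{1,p})^*$. By \eqref{eq:expand} and the ground-state property,
\begin{equation}\label{eq:subgrad}
F(\rho')+\langle v,\rho'\rangle\geq F(\rho)+\langle v,\rho\rangle\qquad\text{for all }\rho'\in\vrepset .
\end{equation}
Let $\rho_k\to\rho$ in $\vrepset$, and let $v_k=v_{\rho_k}-u_k$ be the potentials constructed above. Clearly $v_{\rho_k}\to v_\rho$ in $(W^{1,p})^*$.

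The $u_k$ are bounded in $L^2$. To see this, pick from the approximating sequence of each $\rho_k$ a member whose $\omega_n$ and $b_n$ are within $1/k$ of their limits in $H^1$ and $L^p$, and whose penalized potential has $L^2$-norm at least $\|u_k\|-1$. These members form an approximating sequence for $\rho$, to which Theorem~\ref{th:L2} applies.

Let $u^*$ be a weak limit point of $u_k$. For every dominated state $\Phi$, the energy in the potential $v_k$ is at least $F(\rho_k)+\langle v_k,\rho_k\rangle$. Since $\rho_\Phi$ is bounded and $F$ is lower semicontinuous, we can pass to the limit:
\[
\EE_{u^*}(\Phi)\geq F(\rho)+\langle v_\rho-u^*,\rho\rangle .
\]
Equality holds at a minimizer for $F(\rho)$. By Lemma~\ref{lem:unique}, $u^*-u$ is constant. The embedding $L^2\hookrightarrow(W^{1,p})^*$ is compact, so $v_k\to v$ in norm modulo constants. Finally, \eqref{eq:subgrad} at $\rho$ and at $\rho_k$ gives
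\[
0\leq F(\rho_k)-F(\rho)+\langle v,\rho_k-\rho\rangle\leq\langle v-v_k,\rho_k-\rho\rangle=o(\|\rho_k-\rho\|_{W^{1,p}}).\qedhere
\]
\end{proof}

We close with some consequences and with the questions that our arguments leave open.

\begin{enumerate}
\item Every ground-state density of an atom or molecule in $\R^3$ has a Kohn--Sham potential, by Theorem~\ref{th:main} with $w=0$. Such a density lies in $H^2\subset W^{1,6}$, because the wave function is in $H^2$. By Theorem~\ref{th:reg}, the potential differs from $\Delta\sqrt\rho/\sqrt\rho$ by a locally bounded function on $\{\rho>0\}$. This is consistent with \cite{OpenAI}, where the obstruction lies at infinity. That example also shows that a hypothesis at infinity, as in Corollary~\ref{cor:Lp}(d), cannot simply be dropped. For that particular density, a representation outside Lieb's class by Haycraft is reported in \cite{SuLiu}.

\item For $d=1$ and $p=2$, the set $\vrepset$ is the one in \cite{SPR}. Every potential in $H^{-1}(\T)$ that represents $\rho\in\vrepset$ satisfies \eqref{eq:subgrad}, so by Corollary~\ref{cor:diff} it is unique up to a constant. For interactions satisfying (W2), this answers the questions in \cite{SPR} on the Hohenberg--Kohn theorem and on differentiability, for particles with spin. The existence theorem of \cite{SPR} also allows more general interaction forms, which we do not treat.

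\item For $w=0$, Corollary~\ref{cor:Lp}(a) determines all ensemble ground-state densities of $L^p$ potentials on $\T^d$. With interaction it determines the strictly positive ones. We do not decide which densities with zeros can come from an $L^p$ potential in that case.

\item For interacting particles in $d\geq4$ we obtain $u\in L^2_\loc$, but not boundedness. Stability alone cannot give boundedness in all dimensions. The sphere-valued map $f=x/|x|$ solves $-\Delta f=uf$ with $u=(d-1)/|x|^2$, and by Hardy's inequality $-\Delta-u\geq0$ for $d\geq7$. We do not know whether a smooth positive density can force such a singularity. The interaction $1/|x|$ in $d=2$ is covered by Theorem~\ref{th:main}, but not by Theorem~\ref{th:reg}.
\end{enumerate}

\appendix
\section{Higher regularity on the torus}\label{app}

Throughout this appendix $\Omega=\T^d$ and (W2) holds.

\begin{lemma}\label{lem:converse}
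If $v\in L^p$ with $\max\{1,d/2\}<p<\infty$, then every ensemble ground-state density lies in $W^{2,p}$.
\end{lemma}

\begin{proof}
Let $A\geq1$ be the $(N-1)$-particle Hamiltonian, shifted by a constant. Its form domain is $H^1$, so $|W_x\Psi|\leq C|A^{1/2}\Psi|$. A ground state satisfies $(-\Delta+A)\Psi=(c-v-W_x)\Psi$ for some constant $c$. Kato's inequality gives $-\Delta|\Psi|\leq(c-v)|\Psi|$. Since $p>d/2$, the subsolution $|\Psi|$ is bounded.

With $\gamma=|\nabla\Psi|+|A^{1/2}\Psi|$, the right side of the equation is then bounded by $C(|v|+\gamma)$. Iterating Lemma~\ref{lem:smoothing} gives $\gamma\in L^{2p}$, because $1/(2p)>1/p-1/d$. Therefore
\[
\tfrac12\Delta|\Psi|^2=|\nabla\Psi|^2+|A^{1/2}\Psi|^2+(\Psi,W_x\Psi)+(v-c)|\Psi|^2\in L^p,
\]
and the Calder\'on--Zygmund estimate gives $\rho\in W^{2,p}$.
\end{proof}

\begin{lemma}\label{lem:smooth}
For $d\leq3$, the potential in Corollary~\ref{cor:Lp}\textup{(a)} is smooth if and only if $\rho$ is smooth.
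\end{lemma}

\begin{proof}
Let $\partial^\alpha$ denote derivatives along simultaneous translations of all particles. They commute with $\Delta$ and $W$. After integration over $x_2,\dots,x_N$ they become ordinary derivatives in $x$.

For $\tilde v\in L^2$ we have $\|\tilde v(x_j)\Phi\|\leq C\|\tilde v\|\,\|\Phi\|_{H^2}$. If $v\in H^k$ with $k\geq0$, the operator domain of $H$ is $H^2$ by the Kato--Rellich theorem. Difference quotients in the Schr\"odinger equation then give, by induction on $|\alpha|$,
\begin{equation}\label{eq:transl}
\partial^\alpha\Psi\in H^2\qquad\text{for }|\alpha|\leq k .
\end{equation}
In particular, a smooth potential has a smooth density.

Conversely, let $\rho$ be smooth. Then $v\in L^\infty$. The proof of Theorem~\ref{th:bounded} shows that $|\nabla_j\Psi|\in L^\infty(\T^d)$ for all $j$, since $A$ now has form domain $H^1$. Suppose that $v\in H^k$. By \eqref{eq:transl} and the Sobolev embeddings in $x$,
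\[
|\partial^\alpha\Psi|\in L^\infty,\quad|\nabla_j\partial^\alpha\Psi|\in L^4\quad(|\alpha|\leq k),\qquad
|\nabla_j\partial^\alpha\Psi|,\ |W\partial^\alpha\Psi|\in L^2\quad(|\alpha|\leq k+1).
\]
The Schr\"odinger equation gives
\[
(v-E)|\Psi|^2=\tfrac12\Delta|\Psi|^2-\sum_j|\nabla_j\Psi|^2-(\Psi,W\Psi)-\sum_{j\geq2}(\Psi,v(x_j)\Psi).
\]
We apply $k+1$ derivatives to the right side and check that every term is in $L^2$. The Leibniz rule is justified by averaging $\Psi$ and $v$ over small translations.

The first term is smooth. The kinetic terms give products of type $L^\infty\cdot L^2$ or $L^4\cdot L^4$, and the interaction gives products of type $L^\infty\cdot L^2$. The last sum gives terms $(\partial^\beta\Psi,(\partial^{\beta'}v)(x_j)\partial^{\beta''}\Psi)$. If $\beta'=0$, these are of type $L^\infty\cdot L^2$ because $v$ is bounded. If $0<|\beta'|\leq k$, they are of the same type by \eqref{eq:transl}. If $|\beta'|=k+1$, one integration by parts in $x_j$ bounds the term by $2|\nabla_j\Psi|\,|(\partial^\alpha v)(x_j)\Psi|$ with $|\alpha|=k$, which is again in $L^2$.

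Hence $v\rho\in H^{k+1}$, and so $v\in H^{k+1}$. By induction, $v$ is smooth.
\end{proof}

\end{document}
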